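\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, mathtools, a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\hphi}{\hat\phi}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pari}{par}

\begin{document}

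\title[Prime cubic twists]{Prime cubic twists and the primes represented over $\Q$ by a binary cubic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every non-zero rational number $k$, we show that the elliptic curve $y^2=x^3+kp^2$ has rank one for more than a quarter of the primes $p$, and rank zero for a positive proportion of them. In particular, for every integer $n\ne0$, the number $np$ is a sum of two rational cubes for more than a quarter of the primes. We also show that a primitive irreducible binary cubic form whose cubic field is neither cyclic nor pure represents a positive proportion of the primes over $\Q$. These results come from the equidistribution of Cassels--Tate pairings along primes, combined with the $3$-converse theorem for curves with complex multiplication.
\end{abstract}
\maketitle

\section{Introduction}

The ranks of the twists of an elliptic curve by primes have been studied since the nineteenth century. The oldest example is $x^3+y^3=p$. It has no rational solution for odd $p\equiv2,5\pmod 9$, and Sylvester's conjecture asserts that it has one for $p\equiv 4,7,8\pmod 9$. The conjecture is now known; see Burungale--Tian \cite{BT2}, who complete the work of Elkies, Dasgupta--Voight \cite{DV} and Yin, and also \cite{Kriz, FW}. For the quadratic twists of an arbitrary elliptic curve over $\Q$, a conjecture attributed to J.~Silverman (see \cite{Ono, KL}) predicts that rank zero and positive rank each occur for a positive proportion of the primes.

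For cubic twists of an arbitrary curve, that is for the family $y^2=x^3+kp^2$ with $k$ fixed, much less is known. Heegner point constructions show that $np$ is a sum of two cubes for all $p$ in suitable residue classes when $n=2$ (Satg\'e \cite{Satge}), $n=25$ (Coward \cite{Coward}), $n=3$ (Shu--Yin \cite{SY}), and for some other special $n$. In these families the Selmer groups of the natural $3$-isogenies are small. For general $k$ they can be arbitrarily large, and twisting by one prime changes their dimensions only by a bounded amount once the local conditions at the bad primes are fixed.

If the twisting parameter runs over all integers, Alp\"oge, Bhargava and Shnidman \cite{ABS} proved that a positive proportion of the integers are sums of two cubes and a positive proportion are not. Koymans and Smith \cite{KS} determined the distribution of the $3$-Selmer groups in that family. The primes have density zero, so these theorems say nothing about them. To our knowledge it was not known, for general $n$, that $np$ is a sum of two cubes even for infinitely many $p$.

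Our first result is the analogue of Silverman's conjecture for all families of cubic twists. Densities of sets of primes are always natural densities.

\begin{thm}\label{th:1}
Let $k\in\Q^\times$, and let $E_p$ be the curve $y^2=x^3+kp^2$.
\begin{itemize}
\item[(a)] The primes $p$ for which $E_p(\Q)$ has rank one have lower density greater than $1/4$.
\item[(b)] The primes $p$ for which $E_p(\Q)$ has rank zero have positive lower density. It is greater than $9/100$ if neither $k$ nor $-3k$ is a square.
\end{itemize}
\end{thm}

The choice $k=-432n^2$ gives the following.

\begin{cor}
For every integer $n\neq0$, the primes $p$ such that $np$ is a sum of two rational cubes have lower density greater than $1/4$.
\end{cor}

We outline the argument. What we prove directly is the same statement with the corank of the $3^\infty$-Selmer group in place of the rank. This gives part (b). For part (a) we then use the $3$-converse theorem, quoted as Theorem~\ref{th:conv} below. It is the only recent result on which we depend, and the sources we cite for it are preprints.

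The curve $E_p$ has a $3$-isogeny. The Selmer groups of this isogeny and of its dual carry alternating Cassels--Tate pairings, and the corank is bounded by the dimensions of the two radicals. \textsl{So the Selmer groups need not be small, provided that the pairings have large rank.} We split the primes into finitely many Chebotarev sets. On each of them we show that

$(i)$ each of the two Selmer groups contains a subspace of codimension at most one which does not depend on $p$ (section~\ref{sec:fixed}), and

$(ii)$ the restrictions of the two pairings to these subspaces are jointly equidistributed among all pairs of alternating forms (section~\ref{sec:ct}).

For quadratic twists, the fact that the variation of the Cassels--Tate pairing is governed by Frobenius elements in a fixed field is due to A.~Smith \cite{Smith}. A.~Morgan \cite{Morgan} used it to prescribe the pairing on a fixed Selmer group, following the use of second descents by Y.~Harpaz \cite{Harpaz}. Step $(ii)$ carries this idea over to cubic twists by one prime; the pairings in cubic twist families are also studied in \cite{KS}.

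Since $(ii)$ lets us prescribe the radical itself, we can decide which torsor receives the rational point. Let us say that a binary form $f$ \textit{represents} $t$ over a field $F$ if $f(x,y)=t$ for some $x,y\in F$. If $f$ represents infinitely many primes over $\Q$, then clearly
\begin{equation}\label{eq:loc}
\text{for every prime $v$, the form $f$ represents an element of $\Z_v^\times$ over $\Q_v$.}
\end{equation}
Every primitive integral cubic form with non-zero discriminant satisfies \eqref{eq:loc} (remark~\ref{rmk:prim}).

\begin{thm}\label{th:2}
Let $f\in\Q[x,y]$ be a binary cubic form of discriminant $\Delta\ne0$ which satisfies \eqref{eq:loc}.
\begin{itemize}
\item[(a)] Suppose that $f$ is reducible, or that neither $\Delta$ nor $-3\Delta$ is a square. Then the primes $p$ for which $f(x,y)=p$ has infinitely many rational solutions have positive lower density.
\item[(b)] In the remaining cases the same holds for the equation $f(x,y)=qp$, where $q$ is either $1$ or a prime depending only on $f$.
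\end{itemize}
\end{thm}

Heath-Brown and Moroz \cite{HBM} proved that an irreducible integral cubic form without a fixed divisor takes infinitely many prime values at integer points. Those primes have density zero, whereas Theorem~\ref{th:2} shows that rational points reach a positive proportion. The forms in part (b) are those whose cubic field is cyclic or pure. We have not been able to show that one may always take $q=1$ for them; see remark~\ref{rmk:q}.

\section{Notation and terminology}

We write $G=\Gal(\Qb/\Q)$. For a prime $v$, we let $G_v\subset G$ be a decomposition group, $\sigma_v\in G_v$ a Frobenius element, and $\loc_v$ the restriction to $G_v$ in cohomology. All cochains are continuous and all dimensions are over $\F_3$. Our finite Galois modules have odd order, so the real place plays no role. For an integer $m$, we let $\pari(m)\in\{0,1\}$ be its parity.

For a finite set $S$ of primes, $F_S$ denotes the maximal abelian extension of $\Q$ of exponent $3$ unramified outside $S$. The cyclotomic character identifies $\Gal(F_S/\Q)$ with $\prod_{v\in S}\Z_v^\times/\Z_v^{\times3}$, and sends $\sigma_p$ to the class of $p$.

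\subsection{Cubic twists}\label{sec:twists}
Fix $k\in\Q^\times$. For $t$ in $\Q^\times$ or in $\Q_v^\times$ put
\[ E_t\colon y^2=x^3+kt^2,\qquad E'_t\colon y^2=x^3-27kt^2. \]
Let $\phi\colon E_t\to E'_t$ be the $3$-isogeny
\[ \phi(x,y)=\big((x^3+4kt^2)/x^2,\ y(x^3-8kt^2)/x^3\big), \]
and let $\hphi$ be its dual. Both commute with the automorphisms $[\zeta](x,y)=(\zeta x,y)$, $\zeta\in\mu_3$. The kernel of each is the set of points fixed by $\mu_3$.

If $\mu^3=m$, then $(x,y)\mapsto(\mu^2x,my)$ gives geometric isomorphisms $E_t\to E_{tm}$ and $E'_t\to E'_{tm}$. They commute with $\phi$ and $\hphi$ and are Galois equivariant on the kernels. We use them to identify all the $E_t[\phi]$ with one module $M$, and all the $E'_t[\hphi]$ with one module $M'$. The group $G$ acts on $M$ and $M'$ through the characters of $\Q(\sqrt k)$ and $\Q(\sqrt{-3k})$ respectively. In particular $M\not\cong M'$. The Weil pairing $w\colon M'\times M\to\mu_3$ is perfect and does not depend on $t$. We put
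\[ K=\Q(\sqrt k,\sqrt{-3}),\qquad h=\dim M^G+\dim M'^G\in\{0,1\}. \]
Replacing $k$ by $-27k$ interchanges the two curves, the two isogenies and the two modules. This is what we mean by `symmetry' below.

\subsection{Selmer groups}
Let $\delta$ and $\delta'$ be the Kummer maps of $\phi$ and $\hphi$. Put
\[ L_v(t)=\delta(E'_t(\Q_v))\subset H^1(\Q_v,M),\qquad L'_v(t)=\delta'(E_t(\Q_v))\subset H^1(\Q_v,M'). \]
These two spaces are exact annihilators of each other under local Tate duality, and they depend only on the class of $t$ in $\Q_v^\times/\Q_v^{\times3}$. If $v>3$ and $k,t$ are units at $v$, they are the unramified subspaces. For $t\in\Q^\times$, the local conditions $L_v(t)$ and $L'_v(t)$ define the Selmer groups
\[ A_t\subset H^1(\Q,M),\qquad B_t\subset H^1(\Q,M'). \]
There is an exact sequence $0\to E'_t(\Q)/\phi E_t(\Q)\to A_t\to\Sha(E_t)[\phi]\to0$, and a similar one for $B_t$.

\subsection{The Cassels--Tate pairing}
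The Cassels--Tate pairing on $\Sha(E_t)$ is alternating, and its kernel is the maximal divisible subgroup. The maps induced by $\phi$ and $\hphi$ are adjoint to each other. See \cite{Cassels} and \cite[I.6]{Milne}. Pulling back, we get alternating forms on $A_t$ and on $B_t$ with values in $\frac13\Z/\Z=\F_3$. We denote both by $\langle\ ,\ \rangle_t$, and their radicals by $\rad A_t$ and $\rad B_t$.

We need the description by cochains. Let $a,a'$ be cocycles representing elements of $A_t$. Choose a cochain $u\colon G\to E'_t[3]$ with $\hphi u=a$. Then $du$ is a $2$-cocycle with values in $M'$. Since $H^3(\Q,\Qb^\times)=0$, there is a $2$-cochain $\eta$ with values in $\Qb^\times$ such that $d\eta=du\cup a'$. For each $v$ choose $Q_v\in E'_t(\Qb_v)$ with $d(\hphi Q_v)=a$ on $G_v$. Then $u-dQ_v$ takes values in $M'$, and, up to a universal sign,
\begin{equation}\label{eq:ct}
\langle a,a'\rangle_t=\sum_v\inv_v\big((u-dQ_v)\cup a'-\eta\big).
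\end{equation}
The sum does not depend on the choices. This is the Weil pairing definition of \cite[Proposition~I.6.9]{Milne}, after applying $\phi$ to the cochains with values in $E_t[9]$ which occur there; see also \cite[\S2]{Fisher}.

\section{Proof of Theorem \ref{th:1}}

\subsection{Reduction to alternating forms}
We use the following converse to the theorem of Gross--Zagier and Kolyvagin. It is a special case of the theorem of Fan and Wan \cite{FW} on curves with complex multiplication; see also Kriz \cite{Kriz}. It is also contained in the $p$-converse theorem for all elliptic curves over $\Q$ announced by OpenAI, for which see \cite{Notes}.

\begin{thm}\label{th:conv}
Let $E/\Q$ be an elliptic curve with $j(E)=0$ whose $3^\infty$-Selmer group has corank one. Then $L(E,s)$ has a simple zero at $s=1$. Consequently $E(\Q)$ has rank one and $\Sha(E)$ is finite.
\end{thm}

For $t\in\Q^\times$ put
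\[ \rho(t)=\dim\rad A_t+\dim\rad B_t-h. \]

\begin{lem}\label{lem:rank}
The corank $r$ of the $3^\infty$-Selmer group of $E_t$ satisfies $r\le\rho(t)$ and $r\equiv\rho(t)\pmod2$. If $\rho(t)\le1$, then $E_t(\Q)$ has rank $\rho(t)$ and $\rad A_t=\delta(E'_t(\Q))$.
\end{lem}

\begin{proof}
The kernel--cokernel sequence of $\hphi\circ\phi=3$ on rational points gives
\begin{equation}\label{eq:mw}
\dim\delta(E'_t(\Q))+\dim\delta'(E_t(\Q))=\rank E_t(\Q)+h.
\end{equation}
Let $D,D'$ be the maximal divisible subgroups of $\Sha(E_t)[3^\infty]$ and $\Sha(E'_t)[3^\infty]$, and let $X,X'$ be the finite quotients. The maps $\phi\colon D\to D'$ and $\hphi\colon D'\to D$ are onto, so $\dim D[\phi]+\dim D'[\hphi]=\corank D$. Let $A^\infty\subset A_t$ and $B^\infty\subset B_t$ be the inverse images of $D[\phi]$ and $D'[\hphi]$. By \eqref{eq:mw},
\[ \dim A^\infty+\dim B^\infty=r+h. \]
These subspaces lie in the radicals, so $r\le\rho(t)$.

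By the snake lemma $A_t/A^\infty\cong X[\phi]$ and $B_t/B^\infty\cong X'[\hphi]$. The group $X'[\hphi]$ is dual to $X'/\phi X$. Hence $\#X[\phi]/\#X'[\hphi]=\#X/\#X'$. This is a square, because $X$ and $X'$ carry non-degenerate alternating pairings. Thus $r+h\equiv\dim A_t+\dim B_t\pmod2$. Alternating forms have even rank, so $r\equiv\rho(t)\pmod2$.

If $\rho(t)\le1$, it follows that $r=\rho(t)$. Then $\rank E_t(\Q)=r$. This is clear for $r=0$ and is Theorem~\ref{th:conv} for $r=1$. Now \eqref{eq:mw} shows that the inclusions $\delta(E'_t(\Q))\subset\rad A_t$ and $\delta'(E_t(\Q))\subset\rad B_t$ are equalities.
\end{proof}

\subsection{Reduction to fixed Selmer groups}\label{sec:fixed}
Let $S$ be a finite set of primes which contains $2$, $3$ and the primes at which $k$ is not a unit. We first determine the local condition at the twisting prime.

\begin{lem}\label{lem:local}
Let $p\notin S$. Then $\delta$ maps $M'^{G_p}\subset E'_p(\Q_p)$ isomorphically onto $L_p(p)$, and every non-zero element of $L_p(p)$ is ramified. The symmetric statement holds for $L'_p(p)$.
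\end{lem}

\begin{proof}
The curves $E_1,E'_1$ have good reduction at $p$. So the inertia group at $p$ acts on $E_p[3^\infty]$ and $E'_p[3^\infty]$ through a surjection onto $\mu_3$, and its invariants are $M$ and $M'$. Each of $E_p(\Q_p)$ and $E'_p(\Q_p)$ is the direct sum of its $3$-primary torsion and a uniquely $3$-divisible group. Since $\phi(M)=0$, we get $E'_p(\Q_p)/\phi E_p(\Q_p)=M'^{G_p}$.

Suppose that $P\in M'^{G_p}$ and that $\delta(P)$ is unramified. Then $P=\phi(Q)$ for a point $Q\in E_p[3]$ fixed by inertia. So $Q\in M$ and $P=0$.
\end{proof}

Fix $\tau=(\tau_v)\in\prod_{v\in S}\Z_v^\times/\Z_v^{\times3}$. Let $G(\tau)\subset G$ be the set of elements with image $\tau$ in $\Gal(F_S/\Q)$. Let $\mathcal P(\tau)$ be the set of primes $p\notin S$ with $\sigma_p\in G(\tau)$. Let
\[ A\subset H^1(\Q,M),\qquad B\subset H^1(\Q,M') \]
be the groups of classes which are unramified outside $S$ and lie in $L_v(\tau_v)$, respectively $L'_v(\tau_v)$, for all $v\in S$. For $p\in\mathcal P(\tau)$, the conditions defining $A_p,B_p$ differ from those defining $A,B$ only at $p$.

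For $\sigma\in G(\tau)$ we define a subspace of $A$ by
\[ A(\sigma)=\begin{cases} A, & \text{if $\sigma$ acts on $M$ by $-1$};\\ \{a\in A\mid a(\sigma)=0\}, &\text{if $\sigma$ acts on $M$ by $+1$}.\end{cases} \]
Then $A(\sigma_p)$ is the kernel of $\loc_p$ on $A$. Put $e(\sigma)=1$ if $\sigma$ acts on $M$ by $+1$ and $A(\sigma)=A$, and $e(\sigma)=0$ otherwise. Thus
\begin{equation}\label{eq:e}
e(\sigma_p)=\dim M^{G_p}-\dim\loc_pA.
\end{equation}
Finally put
\[ n(\sigma)=\pari(\dim A(\sigma))+e(\sigma). \]
Define $B(\sigma)$, $e'(\sigma)$ and $n'(\sigma)$ in the same way from $M'$ and $B$.

\begin{lem}\label{lem:compare}
Let $p\in\mathcal P(\tau)$ and $\sigma=\sigma_p$.
\begin{itemize}
\item[(a)] $A(\sigma)$ is a subspace of $A_p$ of codimension at most $e'(\sigma)$, and $B(\sigma)$ is a subspace of $B_p$ of codimension at most $e(\sigma)$.
\item[(b)] $\dim A_p+\dim B_p\equiv n(\sigma)+n'(\sigma)\pmod2$.
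\item[(c)] If $M'$ is trivial, then $e'(\sigma)=1$ and $A_p=A(\sigma)\oplus\delta(M')$. If $M$ is trivial, then $e(\sigma)=1$.
\end{itemize}
\end{lem}

\begin{proof}
(a). The kernel of $\loc_p$ on $A_p$ is $A(\sigma)$. By lemma~\ref{lem:local} its codimension is at most $\dim M'^{G_p}$. This proves the bound if $\loc_pB=0$. If $\loc_pB\ne0$, then $\loc_pB$ is the whole unramified subspace. By global reciprocity $\loc_pA_p$ is orthogonal to it, and so consists of unramified classes. Hence $\loc_pA_p=0$ by lemma~\ref{lem:local}. The second assertion follows by symmetry.

(b). Apply the Greenberg--Wiles formula \cite[Theorem~8.7.9]{NSW} to the pairs $(A_p,B_p)$ and $(A,B)$. Only the terms at $p$ differ, and we get
\[ \dim A_p-\dim B_p=\dim A-\dim B+\dim M'^{G_p}-\dim M^{G_p}. \]
By \eqref{eq:e} we have $n(\sigma)\equiv\dim A+\dim M^{G_p}\pmod 2$, and similarly for $n'(\sigma)$.

(c). If $M'\subset E'_p(\Q)$, then $\delta(M')$ is a line in $A_p$ which is ramified at $p$, by lemma~\ref{lem:local}. Now use (a), and symmetry for the last claim.
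\end{proof}

We say that an alternating form on a space $V$ has \textit{maximal rank} if its radical has dimension $\pari(\dim V)$.

\begin{cor}\label{cor:rho}
Let $p\in\mathcal P(\tau)$ and $\sigma=\sigma_p$. Suppose that the restrictions of $\langle\ ,\ \rangle_p$ to $A(\sigma)$ and $B(\sigma)$ have maximal rank, and that $n(\sigma)+n'(\sigma)-h\le1$. Then $\rho(p)=n(\sigma)+n'(\sigma)-h$.
\end{cor}

\begin{proof}
The rank of the form on $A_p$ is at least the rank of its restriction. So lemma~\ref{lem:compare}(a) gives $\dim\rad A_p\le\pari(\dim A(\sigma))+e'(\sigma)$, and similarly for $B_p$. Thus $0\le\rho(p)\le n(\sigma)+n'(\sigma)-h$. By lemma~\ref{lem:compare}(b) the last two numbers have the same parity.
\end{proof}

\subsection{Counting primes and proof of Theorem \ref{th:1}}
The \textit{type} of $\sigma\in G(\tau)$ is the datum of the signs by which $\sigma$ acts on $M$ and $M'$, together with the subspaces $A(\sigma)$ and $B(\sigma)$. It is a locally constant class function. The type of a prime $p\in\mathcal P(\tau)$ is the type of $\sigma_p$. Restriction of cocycles to $G_K$ gives a homomorphism
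\[ \Theta\colon G_K\longrightarrow\Hom(A,M)\times\Hom(B,M')\times\Gal(F_S/\Q). \]

\begin{lem}\label{lem:types}
\begin{itemize}
\item[(a)] $G_K$ maps onto $\Hom(A,M)\times\Hom(B,M')$.
\item[(b)] Let $\sigma$ be a Haar-random element of $G(\tau)$, and suppose that $M$ is non-trivial. Then $\sigma$ acts on $M$ by each sign with probability $1/2$. Given that the sign is $+1$, the map $a\mapsto a(\sigma)$ is uniformly distributed in $\Hom(A,M)$. The same holds for $M'$ and $B$. If both modules are non-trivial, the data attached to $M$ and to $M'$ are independent.
\end{itemize}
\end{lem}

\begin{proof}
The degree of $K$ is prime to $3$, so restriction to $G_K$ is injective on $A$ and on $B$. Hence $G_K$ maps onto each of the three factors. The image of $\Theta$ is a $\Gal(K/\Q)$-submodule, so it is the sum of its isotypic parts. The three factors are isotypic, of types $M$, $M'$ and $\F_3$. As $M\not\cong M'$, this proves (a). It also shows that $G_{KF_S}$ maps onto the product of those among the first two factors whose module is non-trivial.

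Since $K\cap F_S=\Q$, the image of $\sigma$ in $\Gal(K/\Q)$ is uniformly distributed. If both modules are non-trivial, then $[K:\Q]=4$ and the two signs are independent. Part (b) now follows from the relation $a(\sigma g)=a(\sigma)+\sigma a(g)$ for $g\in G_{KF_S}$.
\end{proof}

Let $\Alt(V)$ denote the space of alternating forms on $V$. The key step is the next proposition. Its proof occupies section~\ref{sec:ct}.

\begin{prop}\label{prop:equi}
Fix a type which occurs in $G(\tau)$, with subspaces $A_0\subset A$ and $B_0\subset B$. As $p$ runs over the primes of this type, the pair of restrictions of $\langle\ ,\ \rangle_p$ to $A_0$ and to $B_0$ is equidistributed in $\Alt(A_0)\times\Alt(B_0)$.
\end{prop}

Let $\pi_m$ be the proportion of forms of maximal rank in $\Alt(\F_3^m)$. The classical count of alternating matrices gives $\pi_0=\pi_1=1$ and
\[ \pi_{2j}=\prod_{i=1}^{j}(1-3^{1-2i})>0.639,\qquad \pi_{2j+1}=\prod_{i=2}^{j+1}(1-3^{1-2i})>0.958. \]

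Suppose that $M$ is non-trivial, and put $m=\dim A$. For $i=0,1$, let $c_i$ be the relative density in $\mathcal P(\tau)$ of the primes for which $n(\sigma_p)=i$ and the form on $A(\sigma_p)$ has maximal rank. If the sign on $M$ is $-1$, then $\dim A(\sigma_p)=m$ and $n(\sigma_p)=\pari(m)$. If the sign is $+1$ and $A(\sigma_p)\neq A$, then $\dim A(\sigma_p)=m-1$ and $n(\sigma_p)=\pari(m-1)$. If the sign is $+1$ and $m=0$, then $n(\sigma_p)=1$. Chebotarev's theorem, lemma~\ref{lem:types} and proposition~\ref{prop:equi} therefore give the following lower bounds.
\[
\begin{array}{c|cccc}
 & m=0 & m=1 & m\ge2\text{ even} & m\ge3\text{ odd}\\ \hline
c_0 & 1/2 & 1/3 & \pi_m/2 & 13\pi_{m-1}/27\\
c_1 & 1/2 & 1/2 & 4\pi_{m-1}/9 & \pi_m/2
\end{array}
\]
In every case
\begin{equation}\label{eq:c}
c_0>0.3,\qquad c_1>0.42.
\end{equation}
If $M'$ is non-trivial, the same bounds hold for the corresponding densities $c'_0,c'_1$.

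\textsl{Case 1: $h=0$.} Both modules are non-trivial, and the conditions on the two sides are independent. By corollary~\ref{cor:rho}, we have $\rho(p)=1$ on a subset of $\mathcal P(\tau)$ of relative density $c_0c'_1+c_1c'_0>0.252$. We have $\rho(p)=0$ on a subset of relative density $c_0c'_0>0.09$. Summing over $\tau$ and applying lemma~\ref{lem:rank}, we get both parts of the theorem.

\textsl{Case 2: $h=1$.} Isogenous curves have the same rank, so by symmetry we may assume that $M=\F_3$ and $M'=\mu_3$. Put $m=\dim A$. By lemma~\ref{lem:compare}(c), for all $p\in\mathcal P(\tau)$ we have $A(\sigma_p)=A$ and
\[ n(\sigma_p)+n'(\sigma_p)-h=\pari(m)+n'(\sigma_p). \]
So $\rho(p)=1$ on a subset of relative density $\pi_mc'_1>0.26$ if $m$ is even, and $\pi_mc'_0>0.28$ if $m$ is odd. This proves (a). If $m=0$, then $\rho(p)=0$ on a subset of relative density $c'_0$. To prove (b), it is therefore enough to find one $\tau$ with $A=0$.

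Let $T$ generate $M$, and let $\kappa\in\Q^\times/\Q^{\times3}$ be $\delta'(T)$ for the curve $E_1$. By \eqref{eq:dprime} below, $\delta'(T)$ for the curve $E_t$ is $\kappa t^{j}$, where $j=\pm1$ does not depend on $t$. Hence $\kappa\tau_v^j\in L'_v(\tau_v)$.

Let $S_1\subset S$ consist of $3$ and the primes congruent to $1$ modulo $3$. For $\ell\in S_1$, let $\psi_\ell\in H^1(\Q,\F_3)$ be a non-zero character ramified only at $\ell$. Every $a\in A$ has the form $\sum_{\ell\in S_1}x_\ell\psi_\ell$, and is orthogonal to $\kappa\tau_v^j$ at each $v\in S_1$. Unramified characters are orthogonal to units, so
\[ \sum_{\ell\in S_1}x_\ell\inv_v(\psi_\ell\cup\kappa)+x_vd_v=0\quad(v\in S_1),\qquad\text{where } d_v=j\inv_v(\psi_v\cup\tau_v). \]
As $\tau$ varies, $(d_v)$ runs over all of $\F_3^{S_1}$. The determinant of this system has degree one in each $d_v$, and contains the monomial $\prod_vd_v$ with coefficient $1$. So it does not vanish identically on $\F_3^{S_1}$. Thus $A=0$ for some $\tau$. \qed

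\section{Interlude on the Cassels--Tate pairing}\label{sec:ct}

We keep $S,\tau,A,B$ as above. The statements of the first two subsections are made for $A$, and they hold for $B$ by symmetry.

\subsection{Twisting the $3$-torsion}
Let $t'=tm$ and $\mu^3=m$. Identify the geometric points of $E'_t$ and $E'_{t'}$ as in section~\ref{sec:twists}. The Galois action on $E'_{t'}$ then becomes
\[ \sigma*P=[\chi(\sigma)]\,\sigma P,\qquad\text{where }\chi(\sigma)=\sigma(\mu^2)/\mu^2. \]
Write $d$ and $d'$ for the coboundary operators of the original and the twisted action.

The group $\mu_3$ acts trivially on both ends of the sequence $0\to M'\to E'_t[3]\to M\to0$, and non-trivially in the middle. Hence
\[ [\zeta]P-P=\beta(\zeta,\hphi P)\qquad(P\in E'_t[3]) \]
for a non-zero, bilinear, Galois equivariant map $\beta\colon\mu_3\times M\to M'$ which does not depend on $t$. For any cochain $u$ with values in $E'_t[3]$, it follows that
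\begin{equation}\label{eq:dprime}
d'u=du+\chi\cup\hphi u,
\end{equation}
where the cup product is formed with $\beta$.

Define a pairing $M\times M\to\F_3$ by $w(\beta(\zeta,x),y)=\zeta^{x\cdot y}$. It is non-zero and Galois invariant. It is symmetric, because $\dim M=1$. Cup products of two $M$-valued cochains will be formed with it. Then $(\chi\cup a)\cup a'=\chi\cup(a\cup a')$.

\begin{lem}\label{lem:cup}
For $a,a'\in A$ we have $a\cup a'=0$ in $H^2(\Q,\F_3)$.
\end{lem}

\begin{proof}
The group $H^2(\Q,\F_3)$ injects into the Brauer group of $\Q(\sqrt{-3})$, so it is enough to check the claim locally. For $v\notin S$ both classes are unramified, and their product is zero. If $\mu_3\not\subset\Q_v$, then $H^2(\Q_v,\F_3)=0$.

Let $v\in S$ and $\mu_3\subset\Q_v$. Then $v\neq3$, so $\dim H^1(\Q_v,M)\le2$. Over $\Q_v$ the curves $E_{\tau_v}$ and $E'_{\tau_v}$ are isomorphic, and both $\phi$ and $\hphi$ become the endomorphism $\sqrt{-3}$ up to automorphisms. So $L_v(\tau_v)$ and $L'_v(\tau_v)$ have the same dimension. They are exact annihilators, so this dimension is at most one. The cup product on $H^1(\Q_v,M)$ is antisymmetric, and hence vanishes on $L_v(\tau_v)$.
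\end{proof}

\subsection{Variation with the prime}
Choose a cocycle in each class of $A$, and denote it by the same letter. For each pair $a,a'$, lemma~\ref{lem:cup} provides a cochain $\gamma=\gamma_{a,a'}\colon G\to\F_3$ with $d\gamma=a\cup a'$, that is,
\begin{equation}\label{eq:gamma}
\gamma(g_1)+\gamma(g_2)-\gamma(g_1g_2)=a(g_1)\cdot g_1a'(g_2).
\end{equation}
Do the same for $B$. These finitely many cocycles and cochains factor through $\Gal(\Omega/\Q)$ for some finite Galois extension $\Omega\supset K$. Let $S^*$ be the union of $S$ and the set of primes ramified in $\Omega$.

\begin{prop}\label{prop:var}
Let $p,p'\in\mathcal P(\tau)$ be distinct primes outside $S^*$ such that $p'/p$ is a cube in $\Q_v$ for all $v\in S^*$. Let $a,a'\in A(\sigma_p)\cap A(\sigma_{p'})$ and $\gamma=\gamma_{a,a'}$. Then
\[ \langle a,a'\rangle_{p'}-\langle a,a'\rangle_p=\varepsilon\big(\gamma(\sigma_{p'}^2)-\gamma(\sigma_p^2)\big), \]
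where $\varepsilon=\pm1$ depends only on sign conventions.
\end{prop}

\begin{proof}
Take $t=p$, $t'=p'$ and $m=p'/p$ in the previous subsection. Let $u,\eta,Q_v$ be data as in \eqref{eq:ct} for $t$. By \eqref{eq:dprime},
\[ d'u\cup a'=d\eta+\chi\cup d\gamma=d(\eta-\chi\cup\gamma). \]
So for $t'$ we may use the same $u$, the cochain $\eta-\chi\cup\gamma$, and suitable points $Q'_v$. Subtracting the two formulas, we obtain
\[ \langle a,a'\rangle_{p'}-\langle a,a'\rangle_p=\sum_v\inv_v(z_v),\qquad z_v=(dQ_v-d'Q'_v)\cup a'+\chi\cup\gamma. \]
We are free to choose $Q_v$ and $Q'_v$ at each $v$. There are three cases.

\noindent$\bullet$ \textit{$v\in S^*$.} Since $m$ is a cube in $\Q_v$, there is $\zeta\in\mu_3$ with $\chi(g)=g(\zeta)/\zeta$ on $G_v$; that is, $\chi=d\zeta$. Then $g*[\zeta]^{-1}P=[\zeta]^{-1}gP$ for $g\in G_v$. Take $Q'_v=[\zeta]^{-1}Q_v$, so that
\[ d'Q'_v=[\zeta]^{-1}dQ_v=dQ_v-\zeta\cup a. \]
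This cocycle still lifts $a$, so the choice is allowed. We get $z_v=\zeta\cup d\gamma+d\zeta\cup\gamma=d(\zeta\cup\gamma)$, and $\inv_v(z_v)=0$.

\noindent$\bullet$ \textit{$v\notin S^*\cup\{p,p'\}$.} Both curves have good reduction at $v$, and the points $3Q_v$ and $3Q'_v$ are rational over $\Q_v$ on their respective curves. So $Q_v$ and $Q'_v$ are unramified. The cochains $a'$, $\chi$ and $\gamma$ are unramified as well. Hence $z_v$ is inflated from $H^2(\widehat\Z,\mu_3)=0$.

\noindent$\bullet$ \textit{$v\in\{p,p'\}$.} By hypothesis $a=dx$ and $a'=dx'$ on $G_v$, for some $x,x'\in M$. Take for $Q_v=Q'_v$ a $3$-torsion point with $\hphi Q_v=x$. By \eqref{eq:dprime} we have $d'Q'_v=dQ_v+\chi\cup x$. Thus
\[ z_v=\chi\cup\psi,\qquad \psi=\gamma-x\cup a'. \]
Here $d\psi=0$, so $\psi$ is an unramified homomorphism $G_v\to\F_3$. The element $\sigma_v^2$ acts trivially on $M$, so $a'(\sigma_v^2)=0$ and $\psi(\sigma_v^2)=\gamma(\sigma_v^2)$. Since $\chi$ is the Kummer cocycle of $m^2$, local class field theory gives
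\[ \inv_v(z_v)=\varepsilon\ord_v(m^2)\,\psi(\sigma_v)=\varepsilon\ord_v(m)\,\gamma(\sigma_v^2). \]

As $\ord_{p'}(m)=1$ and $\ord_p(m)=-1$, the proposition follows.
\end{proof}

\subsection{Equidistribution}

\begin{proof}[\textbf{Proof of proposition \ref{prop:equi}}]
Let $L$ be the compositum of $F_{S^*}$ and the fixed field of $\ker\Theta$. It is Galois over $\Q$, abelian over $K$, and unramified outside $S^*$. All our cocycles vanish on $G_L$. The conjugacy class of $\sigma_p$ in $\Gal(L/\Q)$ determines the type of $p$, and also the class of $p$ modulo cubes at each $v\in S^*$.

Let $\mathcal C\subset G(\tau)$ be the inverse image of one conjugacy class of $\Gal(L/\Q)$ of the given type. It is enough to prove equidistribution among the primes $p\notin S^*$ with $\sigma_p\in\mathcal C$.

Choose bases $a_1,\dots,a_r$ of $A_0$ and $b_1,\dots,b_s$ of $B_0$. Taking the entries above the diagonal identifies $\Alt(A_0)\times\Alt(B_0)$ with $\F_3^N$, where $N=\binom r2+\binom s2$. Define
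\[ \Gamma\colon G\to\F_3^N,\qquad\Gamma=\big((\gamma_{a_i,a_j})_{i<j},\ (\gamma_{b_i,b_j})_{i<j}\big). \]
By proposition~\ref{prop:var}, for $\sigma_p\in\mathcal C$ the pair of forms attached to $p$ is $\varepsilon\Gamma(\sigma_p^2)$ plus a vector independent of $p$. This holds for every choice of $\sigma_p$. Every element of the image of $\mathcal C$ in $\Gal(\Omega L/\Q)$ is a Frobenius element, so $\sigma\mapsto\Gamma(\sigma^2)$ is a class function on $\mathcal C$. By Chebotarev's theorem, it remains to show that this function is uniformly distributed on each coset $\sigma G_L$.

Let $g\in G_L$ and $\sigma\in G$. By \eqref{eq:gamma},
\begin{equation}\label{eq:central}
\Gamma(\sigma g)=\Gamma(g\sigma)=\Gamma(\sigma)+\Gamma(g).
\end{equation}
So $\Gamma$ is a homomorphism on $G_L$, and $\Gamma(\sigma^{-1}g\sigma)=\Gamma(g)$. Writing $(\sigma g)^2=\sigma^2(\sigma^{-1}g\sigma)g$, we find
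\[ \Gamma\big((\sigma g)^2\big)=\Gamma(\sigma^2)+2\,\Gamma(g). \]
We are thus reduced to showing that $\Gamma(G_L)=\F_3^N$.

Let $g_1,g_2\in G_K$, and write $g_1g_2=g\,g_2g_1$. Since $L/K$ is abelian, $g\in G_L$. From \eqref{eq:central} and \eqref{eq:gamma} we get
\[ \gamma_{a_i,a_j}(g)=\gamma_{a_i,a_j}(g_1g_2)-\gamma_{a_i,a_j}(g_2g_1)=a_i(g_2)\cdot a_j(g_1)-a_i(g_1)\cdot a_j(g_2), \]
and likewise for the $b_i$. Fix $i<j$. By lemma~\ref{lem:types}(a) we can choose $g_1$ so that $a_i$ is the only member of the two bases which is non-zero at $g_1$. Choose $g_2$ in the same way for $a_j$. Then $\Gamma(g)$ is a non-zero multiple of the coordinate vector indexed by $(a_i,a_j)$. The same argument applies to $(b_i,b_j)$. Hence $\Gamma(G_L)=\F_3^N$.
\end{proof}

\section{The case of binary cubic forms}

\subsection{The class attached to a form}
Let $f$ be a binary cubic form over $\Q$ of discriminant $\Delta\neq0$, and take $k=\Delta/4$. Let $C_t$ be the smooth plane cubic $f(x,y)=tz^3$. The following lemma is classical (compare \cite{BES}). We include a proof because we need the class to be independent of $t$.

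\begin{lem}\label{lem:xi}
There is a class $\xi\in H^1(\Q,M)$ with the following properties, for every field $F\supset\Q$.
\begin{itemize}
\item[(a)] $\xi$ vanishes over $F$ if and only if $f$ has a zero in $\mathbf P^1(F)$.
\item[(b)] Let $t\in F^\times$. Then $C_t(F)\ne\emptyset$ if and only if the restriction of $\xi$ lies in $\delta(E'_t(F))$. In that case $C_t\cong E_t$ over $F$.
\end{itemize}
\end{lem}

\begin{proof}
The quadratic and cubic covariants $H$ and $J$ of $f$ satisfy $4H^3=J^2+27\Delta f^2$, and $H$ has no zero in common with $f$. So $\pi=(H/z^2,J/2z^3)$ is a map $C_t\to E'_t$ of degree $3$. Its fibre over the origin is the set $Z$ of points with $z=0$, which is the set of zeros of $f$.

Over $\overline F$, take a point of $Z$ as the origin of $C_t$. Then $\pi$ is a $3$-isogeny which carries the automorphism $z\mapsto\zeta z$ to $[\zeta]$. The ring $\Z[\mu_3]$ has only one ideal of index $3$, so $\pi$ is geometrically isomorphic to $\phi$ as a cover of $E'_t$. In other words, $C_t$ is a $\phi$-covering of $E'_t$.

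The class of such a covering in $H^1(F,M)$ is the class of the torsor $\pi^{-1}(O)=Z$. The covering has an $F$-point exactly when its class lies in $\delta(E'_t(F))$, and it is then isomorphic to $E_t$. The scheme $Z$ is defined over $\Q$ and does not depend on $t$. There are only two simply transitive actions of $M$ on three points, and they differ by $-1$. So the class is $\pm\xi$, where $\xi$ is the class for $t=1$. Both assertions follow.
\end{proof}

\begin{rmk}\label{rmk:prim}
Suppose that $f$ is integral and primitive. If $f$ does not vanish at every point of $\mathbf P^1(\F_v)$, it represents a unit over $\Q_v$. Otherwise $v=2$ and $f\equiv xy(x+y)\pmod 2$. Then $f$ has a zero over $\Q_2$ by Hensel's lemma. So $C_1(\Q_2)$ is infinite, and $f$ represents $1$ over $\Q_2$. Thus \eqref{eq:loc} holds.
\end{rmk}

\subsection{Proof of Theorem \ref{th:2}}
The next proposition holds for any $k$, $S$ and $\tau$ as in section~\ref{sec:fixed}.

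\begin{prop}\label{prop:xi}
Let $0\ne\xi\in A$. If $M$ is trivial, assume that $\dim A$ is odd. If $M'$ is trivial, assume that $\dim B$ is even. Then there is a set of primes $p$ of positive density for which $E_p(\Q)$ has rank one and $\xi\in\delta(E'_p(\Q))$.
\end{prop}

\begin{proof}
We claim that some type occurring in $G(\tau)$ has the following properties:
\begin{itemize}
\item[(i)] $A(\sigma)$ has odd dimension and contains $\xi$, and $e(\sigma)=\dim M^G$;
\item[(ii)] $B(\sigma)$ has even dimension, and $e'(\sigma)=\dim M'^G$.
\end{itemize}
For a trivial module, the corresponding condition holds for every type, by lemma~\ref{lem:compare}(c) and our assumptions.

Suppose that $M$ is non-trivial. If $\dim A$ is odd, we ask that $\sigma$ act on $M$ by $-1$. If $\dim A$ is even, it is at least $2$. We then ask that $\sigma$ act by $+1$, and that $a\mapsto a(\sigma)$ be non-zero and kill $\xi$.

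Suppose that $M'$ is non-trivial. If $\dim B$ is even, we ask that $\sigma$ act on $M'$ by $-1$. If $\dim B$ is odd, we ask that $\sigma$ act by $+1$ and that $B(\sigma)\ne B$.

By lemma~\ref{lem:types}(b) these requirements can be met together. This proves the claim.

For this type $n(\sigma)+n'(\sigma)-h=1$. By proposition~\ref{prop:equi}, there is a set of primes of this type, of positive density, for which the form on $A(\sigma_p)$ has radical $\F_3\xi$ and the form on $B(\sigma_p)$ is non-degenerate. For these primes $\rho(p)=1$, by corollary~\ref{cor:rho}.

By (ii) and lemma~\ref{lem:compare}(a),(c), we have $A_p=A(\sigma_p)+\delta(M'^G)$. The second summand comes from rational points, so it lies in $\rad A_p$. Hence $\xi\in\rad A_p$, and lemma~\ref{lem:rank} finishes the proof.
\end{proof}

Now let $f$ be as in Theorem~\ref{th:2}, and let $\xi$ be the class of lemma~\ref{lem:xi}. Only three points of $C_t$ have $z=0$. So $f(x,y)=t$ has infinitely many rational solutions as soon as $\xi\in\delta(E'_t(\Q))$ and $E_t(\Q)$ has positive rank. If $f$ is reducible, then $\xi=0$, and Theorem~\ref{th:1}(a) gives the result.

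Suppose that $f$ is irreducible, so that $\xi\neq0$. Take $S$ large enough that $\xi$ is unramified outside $S$. For $v\in S$, use \eqref{eq:loc} to choose a unit $\tau_v$ represented by $f$ over $\Q_v$. Then $\xi\in A$ by lemma~\ref{lem:xi}(b). If neither $\Delta$ nor $-3\Delta$ is a square, both modules are non-trivial and proposition~\ref{prop:xi} applies. This proves part (a).

For part (b), one of the two modules is trivial. Let $U\in\{A,B\}$ be its Selmer group, which is a space of cubic Dirichlet characters. If $\dim U$ has the parity required in proposition~\ref{prop:xi}, we take $q=1$.

Otherwise, either $U=B$ has odd dimension, or $U=A$ has even dimension and contains $\xi$. By Dirichlet's theorem there is a prime $q\equiv2\pmod3$ outside $S$ such that $\loc_qU\neq0$ and, if $U=A$, also $\loc_q\xi=0$. If $U=B$, then $\loc_q\xi=0$ holds automatically, because $H^1(\Q_q,\mu_3)$ has no non-zero unramified class.

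Replace $k$ by $kq^2$, the set $S$ by $S\cup\{q\}$, and $\tau_v$ by $\tau_v/q$ for $v\in S$, and put $\tau_q=1$. This changes the local conditions defining $A$ and $B$ only at $q$. So $\xi$ lies in the new group $A$. Since $\mu_3^{G_q}=0$, lemma~\ref{lem:local} shows that the new condition at $q$ for the trivial module is zero. Thus $U$ is replaced by the kernel of $\loc_q$ on $U$, whose dimension has the required parity. Proposition~\ref{prop:xi} now applies to the curves $E_{qp}$ of the original family. \qed

\begin{rmk}\label{rmk:q}
The prime $q$ is needed because of lemma~\ref{lem:compare}(c): the characters in $U$ are trivial at every $p\in\mathcal P(\tau)$, so the twisting prime cannot lower $\dim U$. It can only add a class ramified at $p$. Proposition~\ref{prop:var} says nothing about the pairing with such a class.
\end{rmk}

\end{document}
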